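\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.7cm,vmargin=3.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Lv}{\mathcal{L}_v}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{A Weyl problem for Calabi-Yau threefolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper treats the global version of the boundary value problem for Calabi-Yau threefolds set up by Donaldson and Lehmann in \cite{DL2}. Let $Z$ be a compact connected complex threefold with strongly pseudoconvex boundary $M$, carrying a nowhere vanishing holomorphic $3$-form $\Psi+i\hat\Psi$. The real part $\Psi$ determines this structure up to complex conjugation \cite{Hitchin}. We call $(Z,\Psi)$ a \emph{filling} of the closed $3$-form $\psi=\Psi|_M$. The problem is to decide, for a given $\psi$, whether there is a filling and whether it is unique. We will do this for $M=S^5$, under a curvature condition on $\psi$.

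The theorems of \cite{DL2}, and of the earlier paper \cite{DL1}, are perturbative. They start from a solution at which a finite dimensional obstruction space vanishes, and they reach the boundary values in some small neighbourhood. The global model pointed out in \cite{DL1} is Weyl's problem, solved by Nirenberg \cite{Nirenberg} and Pogorelov: a metric of positive curvature on $S^2$ is induced on the boundary of a unique convex body. That theorem rests on a priori estimates. As far as we know, none have been available for the Calabi-Yau problem, apart from symmetric cases that reduce to classical equations.

To state our condition we need some structure from \cite{DL1}. A form with a filling is \emph{strongly pseudoconvex}. This means that it can be written as $\psi=\theta\wedge\alpha$, where $\theta$ is a contact form with Reeb field $v$, and $\alpha$ and $\omega=d\theta$ satisfy $i_v\alpha=0$, $\alpha\wedge\omega=0$ and $\alpha^2=\omega^2$. On $H=\ker\theta$ there is then a complex structure $K$ for which $\alpha+i\omega$ has type $(2,0)$. It depends only on $\psi$, and it is not the CR structure of a filling. Types will refer to $K$ unless we say otherwise. The form
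$$\rho=\Lv\alpha$$
is real and of type $(1,1)$. In a formulation which \cite{DL1} credits to Bryant, the core of the problem is to find the form $\beta$ with $\hat\Psi|_M=\theta\wedge\beta$. After conjugating if necessary, $\beta$ is a positive $(1,1)$-form on $H$ with
\begin{equation}\label{main}
\beta^2=\alpha^2,\qquad d(\theta\wedge\beta)=0 .
\end{equation}
We call any such $\beta$ a \emph{solution} for $\psi$.

A Hermitian metric $\sigma$ on $(H,K)$ has a Chern curvature tensor $R^\sigma$, defined in Section \ref{sec-bound}. For $\xi\in H^{1,0}$ put $R^\sigma[\xi]=R^\sigma_{A\bar BC\bar D}\xi^A\bar\xi^B\xi^C\bar\xi^D$, and write $\sigma[\xi]$ and $\rho[\xi]$ for the Hermitian forms of $\sigma$ and $\rho$. We say that a strongly pseudoconvex form $\psi$ is \emph{positively curved} if there is some Hermitian metric $\sigma$ with
\begin{equation}\label{positive}
\tfrac12\,\rho[\xi]\,\sigma[\xi]-R^\sigma[\xi]>0\qquad\text{for all }\xi\neq0 .
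\end{equation}
This is an open, diffeomorphism invariant condition on $\psi$ alone. It holds, for instance, when $\rho$ is itself a Hermitian metric of holomorphic sectional curvature less than $\frac12$. For the \emph{round form} $\psi_0=\Re(dz_1dz_2dz_3)|_{S^5}$ this curvature is the constant $\frac16$. Let $\cP$ be the space of positively curved forms on $S^5$, with the $C^\infty$ topology, and let $\cP_0$ be the connected component of $\psi_0$. Our main theorem is the following.

\begin{thm}\label{thm1}
Every $\psi\in\cP_0$ has a filling, which is a Stein manifold diffeomorphic to the $6$-ball. Any two fillings of $\psi$ are related by a diffeomorphism which preserves $\Psi$ and is the identity on $S^5$.
\end{thm}

The uniqueness statement makes no assumption on the topology of the fillings, and does not ask them to be close to each other. In particular the round ball is the only filling of $\psi_0$. The ``enhancements'' of \cite{DL2} do not appear, because $H^3(B^6,S^5)=0$. The analytic part of the proof is an a priori estimate which is valid on any $5$-manifold, and in which the constant $\frac12$ is optimal.

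\begin{thm}\label{thm2}
Let $\psi_k$ be closed $3$-forms on a closed oriented $5$-manifold, converging in $C^\infty$ to a positively curved form. Then any sequence $\beta_k$ of solutions for $\psi_k$ has a subsequence which converges in $C^\infty$. This is false if $>$ is replaced by $\geq$ in \eqref{positive}.
\end{thm}

Three questions are left open. We do not know whether $\cP$ is connected, whether a curvature hypothesis is necessary for existence on $S^5$, or whether the fillings in Theorem \ref{thm1} always immerse in $\bC^3$.

The paper is arranged as follows. Section \ref{sec-background} collects background and the local theory. In Section \ref{sec-bound} we bound $\beta$. Equation \eqref{main} resembles the equation for a Ricci-flat K\"ahler metric, but we have no potential function, so the usual route through a $C^0$ estimate is not available. Instead we show that the non-integrability of $H$ makes one Ricci contraction of the curvature of $\beta$ equal to the trace-free part of $\rho$. This supplies a good term in the Chern--Lu formula \cite{Yau}, and the maximum principle then applies directly. Curvature hypotheses play a comparable role in the work of Tosatti, Weinkove and Yau \cite{TWY} on almost K\"ahler manifolds and of Ma, Trudinger and Wang \cite{MTW} on optimal transport. There is also a curvature criterion in \cite[Appendix C]{DL1}, but that is a condition on a given solution and concerns the linearised problem. In Section \ref{sec-higher} we bound all derivatives of $\beta$, by the method of Evans and Krylov followed by rescaling to the Heisenberg group.

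Theorem \ref{thm1} is proved in Section \ref{sec-proof}. Estimates on the boundary do not by themselves prevent a singular point from forming inside $Z$. We exclude this using a volume bound, Reid's results on canonical singularities, and the theorem of Eliashberg, Floer and McDuff \cite{McDuff}, in a form given in Appendix \ref{appendix}. The closest result that we know of is McLean's \cite{McLean}, that a normal isolated threefold singularity whose link is the standard contact sphere is smooth. It does not apply here, since $M$ need not be a link. Section \ref{sec-examples} gives an explicit unbounded family in $\cP_0$, and the example which shows that Theorem \ref{thm2} is sharp.

\section{Background}\label{sec-background}

\subsection{The equation on the boundary}

Throughout, $M$ is a closed connected oriented $5$-manifold, and the orientation fixes the sign of $\theta$. Convergence is in $C^\infty$ unless stated otherwise. Let $\Omega^p_H$ be the space of $p$-forms annihilated by $i_v$. On this space
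\begin{equation}\label{dH}
d=d_H+\theta\wedge\Lv,\qquad d_H^2=-\omega\wedge\Lv .
\end{equation}
We have $d_H\omega=d_H\alpha=0$, and the second equation in \eqref{main} is $d_H\beta=0$. If $\psi_k\to\psi$ are strongly pseudoconvex, the proof of Gray's theorem gives diffeomorphisms, tending to the identity, which match the contact distributions. So in such a sequence we may assume that $H$ is fixed.

A $3$-plane in $\Lambda^2H^*$ which contains $\omega$, and on which the wedge product is positive definite, is the space of self-dual forms of a unique metric on $H$ with volume form $\omega^2/2$. Write $\Omega^-_H$ for the anti-self-dual forms. For such a metric $d_H^*=-{*d_H*}$, and there is a Weitzenb\"ock formula \cite[Section 2.1]{DL1}
\begin{equation}\label{weitz}
d_Hd_H^*+d_H^*d_H=\nabla_H^*\nabla_H+\mathcal R\qquad\text{on }\Omega^-_H ,
\end{equation}
where $\nabla_H$ is a covariant derivative along $H$ and $\mathcal R$ has order zero. (On general forms there is a further term, in which $\nabla_v$ is composed with the infinitesimal rotation defined by $\omega$. That rotation acts trivially on anti-self-dual forms.) For a left invariant metric on the Heisenberg group the right hand side is $-\sum Y_i^2$, where $Y_1,\dots,Y_4$ is a left invariant orthonormal frame of $H$.

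A solution $\beta$ gives the $3$-plane spanned by $\omega,\alpha,\beta$, and we put
$$\cH_\beta=\{\gamma\in\Omega^-_H: d_H\gamma=0\}.$$

\begin{lemma}\label{lem-locuniq}
Let $\psi_k\to\psi$, and let $\beta_k,\beta_k'$ be solutions for $\psi_k$ which both converge to a solution $\beta$ with $\cH_\beta=0$. Then $\beta_k=\beta_k'$ for large $k$.
\end{lemma}
\begin{proof}
The form $\gamma_k=\beta_k-\beta_k'$ has zero wedge product with $\omega_k$, $\alpha_k$ and $\beta_k+\beta_k'$. So it is anti-self-dual for the metric defined by these three forms, and these metrics converge to that of $\beta$. Since $d_H\gamma_k=0$ we also have $d_H^*\gamma_k=0$. By \eqref{weitz} and H\"ormander's subelliptic estimates, each Sobolev norm of $\gamma_k$ is bounded by a fixed multiple of its $L^2$ norm. If infinitely many $\gamma_k$ were non-zero, a subsequence of $\gamma_k/\|\gamma_k\|_{L^2}$ would converge to a non-zero element of $\cH_\beta$.
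\end{proof}

\subsection{Stein spaces with boundary}\label{sec-stein}

For a solution $\beta$, the closed form $\Phi=\theta\wedge(\alpha+i\beta)$ spans the canonical bundle of a strongly pseudoconvex CR structure on $M$. By the theorems of Boutet de Monvel \cite{BdM} and Harvey and Lawson \cite{HL}, this CR manifold is the smooth boundary of a unique compact normal Stein space $X_\beta$, with finitely many singular points. CR functions extend holomorphically to $X_\beta$.

If $f=(f_1,f_2,f_3)$ are CR functions, then
\begin{equation}\label{jac}
df_1\wedge df_2\wedge df_3=j_f\,\Phi
\end{equation}
defines a CR function $j_f$. When $j_f\not\equiv0$, the same equation defines a meromorphic extension of $\Phi$ to $X_\beta$, which does not depend on $f$. It has no zeros or poles near $M$. Its divisor is therefore compact, and so empty. Thus $\Phi$ extends to a nowhere vanishing holomorphic $3$-form on the smooth part of $X_\beta$. We write $\int|\Phi|^2$ for the integral of its volume form. If $\beta$ comes from a filling $Z$, then $X_\beta$ is the Remmert reduction of $Z$.

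\subsection{The local theory on the ball}

On a filling, let $J$ be the operator on $3$-forms which is $-i$ on types $(3,0)$ and $(2,1)$, and $i$ on types $(1,2)$ and $(0,3)$. In this subsection types refer to the complex structure of $Z$. We use the following case of the results of Donaldson and Lehmann.

\begin{proposition}[{\cite[Theorem 1 and Section 4.1]{DL2}}]\label{prop-DL}
Let $(Z,\Psi)$ be a Stein filling of $\psi$ which is diffeomorphic to $B^6$, and let $\beta$ be the corresponding solution.
\begin{enumerate}
\item[(i)] For each $\gamma\in\cH_\beta$ there is a real $3$-form $\chi$ on $Z$ with $d\chi=dJ\chi=0$, $\chi|_M=0$ and $J\chi|_M=\theta\wedge\gamma$.
\item[(ii)] If $\cH_\beta=0$, and $\psi_k$ are closed forms converging to $\psi$, then for large $k$ there are fillings $(Z,\Psi_k)$ of $\psi_k$ with $\Psi_k\to\Psi$.
\end{enumerate}
\end{proposition}

In the notation of \cite{DL2}, the deformation space $\hat{\mathcal K}$ of a Stein filling is isomorphic to $\cH_\beta$. This gives (i), and it shows that $\Psi$ is rigid when $\cH_\beta=0$. We verify the hypothesis of (ii) by $L^2$ Hodge theory, for a metric of the kind used by Donnelly and Fefferman \cite{DF}.

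\begin{lemma}\label{lem-H0}
In the situation of Proposition \ref{prop-DL} we have $\cH_\beta=0$.
\end{lemma}
\begin{proof}
Let $r\leq0$ be a strictly plurisubharmonic defining function on $Z$, and give the interior the complete K\"ahler metric $-i\partial\db\log(-r)$. Smooth $1$-forms on $Z$ have norm $O(|r|^{1/2})$, the forms $\partial r,\db r$ have norm $O(|r|)$, and the volume form is $O(r^{-4})$. Hence a smooth $2$-form which vanishes at all points of $M$ is in $L^2$. So is a smooth $3$-form whose restriction to $H\subset TM$ is zero.

Given $\gamma\in\cH_\beta$, take $\chi$ as in (i). Then $\phi=\chi+iJ\chi$ is a closed $L^2$ form of type $(3,0)+(2,1)$, and its harmonic projection $\phi_0$ has the same type. As $H^3(Z,M)=0$, we can write $\chi=d\eta$ with $\eta|_M=0$. After subtracting a form $d(r\xi)$ from $\eta$, we may assume that $\eta$ vanishes at all points of $M$, so $\eta\in L^2$. By completeness $\chi$ has zero harmonic projection. Thus $\Re\phi_0=0$, and by type $\phi_0=0$. It follows that $\phi$ is an $L^2$ limit of derivatives of compactly supported forms.

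Extend $\gamma$ to a smooth $2$-form $\tau$ on $Z$. Since $d_H\gamma=0$, the form $d\tau$ is in $L^2$. Therefore
$$0=\int_Z\phi\wedge d\tau=\pm i\int_M\theta\wedge\gamma\wedge\gamma ,$$
and the anti-self-dual form $\gamma$ is zero.
\end{proof}

\section{The bound on $\beta$}\label{sec-bound}

\subsection{Hermitian metrics on the contact distribution}

Fix a strongly pseudoconvex form $\psi$. We work with local coframes $e^1,e^2\in\Omega^{1,0}_H$ which are \emph{unimodular}, meaning that
$$\alpha+i\omega=2\,e^1\wedge e^2 .$$
We write $(1,1)$-forms as $\sigma=i\sigma_{A\bar B}e^A\wedge\bar e^B$, so $\sigma[\xi]=\sigma_{A\bar B}\xi^A\bar\xi^B$. The equation $\beta^2=\alpha^2$ says that $\det(\beta_{A\bar B})=1$.

From $d_H(e^1\wedge e^2)=0$ we see that $d_He^A$ has no $(0,2)$-component. Hence $d_H=\partial+\db$, as on a complex manifold. The form $\omega$ has type $(2,0)+(0,2)$, so \eqref{dH} gives
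\begin{equation}\label{d2}
(d_H^2f)^{1,1}=0\qquad\text{for every function }f .
\end{equation}
For a Hermitian metric $\sigma$ there is a unique matrix $\Gamma^A_B\in\Omega^1_H$ such that $T^A=d_He^A+\Gamma^A_B\wedge e^B$ has type $(2,0)$ and
$$d_H\sigma_{A\bar B}=\sigma_{C\bar B}\Gamma^C_A+\sigma_{A\bar C}\overline{\Gamma^C_B}.$$
This defines a connection on $H^{1,0}$ in the directions of $H$. Its $(0,1)$-part does not depend on $\sigma$, and $T=0$ if and only if $d_H\sigma=0$. By \eqref{d2}, the matrix $F=(d_H\Gamma+\Gamma\wedge\Gamma)^{1,1}$ transforms as a tensor and is skew-Hermitian. We define $R^\sigma$ by
$$\sigma_{E\bar B}F^E_A=R^\sigma_{A\bar BC\bar D}\,e^C\wedge\bar e^D ,$$
so that $\overline{R^\sigma_{A\bar BC\bar D}}=R^\sigma_{B\bar AD\bar C}$.

The next lemma shows how the contact structure enters.

\begin{lemma}\label{lem-ricci}
Let $\beta$ be a solution and $R=R^\beta$. In a unimodular coframe which is unitary for $\beta$,
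\begin{gather}
R_{1\bar1C\bar D}+R_{2\bar2C\bar D}=0,\label{trace}\\
R_{1\bar12\bar D}-R_{2\bar11\bar D}=-\tfrac12\rho_{2\bar D},\qquad
R_{1\bar22\bar D}-R_{2\bar21\bar D}=\tfrac12\rho_{1\bar D},\label{bianchi}\\
R_{1\bar11\bar1}+R_{1\bar12\bar2}=\tfrac12(\rho_{1\bar1}-\rho_{2\bar2}).\label{ricci}
\end{gather}
Thus $\sum_CR_{A\bar BC\bar C}$ is the trace-free part of $\rho_{A\bar B}$.
\end{lemma}
\begin{proof}
We have $d_He^A=-\Gamma^A_B\wedge e^B$, so $0=d_H(e^1\wedge e^2)=-\tr\Gamma\wedge e^1\wedge e^2$. The imaginary form $\tr\Gamma$ therefore has type $(1,0)$, and so vanishes. This gives \eqref{trace}.

Let $\tau^A$ be the $(0,1)$-part of $\Lv e^A$. Since $\Lv(\alpha+i\omega)=\rho$ we have $\rho=2(e^1\wedge\tau^2-e^2\wedge\tau^1)$, that is,
$$\tau^1=-\tfrac i2\rho_{2\bar D}\bar e^D,\qquad\tau^2=\tfrac i2\rho_{1\bar D}\bar e^D .$$
By \eqref{dH}, $(d_H\Gamma+\Gamma\wedge\Gamma)^A_B\wedge e^B=\omega\wedge\Lv e^A$. The $(2,0)$-part of $\omega$ is $-ie^1\wedge e^2$, so the $(2,1)$-part of this identity is
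$$(R_{1\bar A2\bar D}-R_{2\bar A1\bar D})\,e^1\wedge e^2\wedge\bar e^D=-i\,e^1\wedge e^2\wedge\tau^A .$$
This is \eqref{bianchi}. Now use its first equation with $D=2$, and the conjugate of its second equation with $D=1$:
$$R_{1\bar12\bar2}=R_{2\bar11\bar2}-\tfrac12\rho_{2\bar2}=R_{2\bar21\bar1}+\tfrac12(\rho_{1\bar1}-\rho_{2\bar2}).$$
With \eqref{trace} this gives \eqref{ricci}. The last statement follows because the first vector of the frame can be any unit vector.
\end{proof}

\subsection{A Schwarz lemma}

For a solution $\beta$ define a real operator $\Delta$ on functions by $\Delta f\,\beta^2=2\beta\wedge i\partial\db f$. It satisfies $\Delta f\leq0$ at a maximum of $f$. Since $\theta\wedge\beta$ is closed, Stokes' theorem gives
\begin{equation}\label{divform}
\int g\,\Delta f\;\theta\wedge\beta^2=-2\Re\int\theta\wedge\beta\wedge i\partial g\wedge\db f
\end{equation}
for real $f$ and $g$. So $\Delta$ is a sub-Laplacian in divergence form.

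\begin{lemma}\label{lem-schwarz}
Let $\beta$ be a solution and $\sigma$ any Hermitian metric, possibly defined only locally. Put $u=\tr_\beta\sigma$. At a point, take a unimodular coframe in which $\beta$ is the identity and $\sigma$ is diagonal, with entries $\mu_1\geq\mu_2$. Then
$$\Delta u\geq\tfrac12(\rho_{1\bar1}-\rho_{2\bar2})(\mu_1-\mu_2)-\sum_{A,C}R^\sigma_{A\bar AC\bar C}.$$
\end{lemma}
\begin{proof}
We have $u=|\iota|^2$, where $\iota$ is the identity map from $(H^{1,0},\beta)$ to $(H^{1,0},\sigma)$. The two connections have the same $(0,1)$-part, so $\nabla^{0,1}\iota=0$. By \eqref{d2}, the $(1,1)$-part of the second exterior covariant derivative of $\iota$ is $F^\sigma\iota-\iota F^\beta$, with no derivative along $v$. The usual calculation therefore gives
$$\partial\db|\iota|^2=\langle\nabla^{1,0}\iota,\nabla^{1,0}\iota\rangle-\langle F^\sigma\iota-\iota F^\beta,\iota\rangle .$$
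Taking the trace with respect to $\beta$,
$$\Delta u=|\nabla^{1,0}\iota|^2+\sum_{A,C}\mu_AR^\beta_{A\bar AC\bar C}-\sum_{A,C}R^\sigma_{A\bar AC\bar C}.$$
Now apply Lemma \ref{lem-ricci}.
\end{proof}

\begin{proposition}\label{prop-C0}
Under the hypothesis of Theorem \ref{thm2}, the $\beta_k$ are bounded in $C^0$.
\end{proposition}
\begin{proof}
Take a metric $\sigma$ satisfying \eqref{positive} for the limiting form. Its $(1,1)$-parts with respect to the structures $K_k$ are metrics $\sigma_k\to\sigma$. So for large $k$ the left hand side of \eqref{positive} is at least some $\delta>0$ on unit vectors. All constants below are independent of $k$, which we drop from the notation.

In Lemma \ref{lem-schwarz} the dual frame is $\sqrt{\mu_1}\,\xi_1,\sqrt{\mu_2}\,\xi_2$, where $\xi_1,\xi_2$ are orthonormal for $\sigma$. The product $\mu_1\mu_2=\sigma^2/\alpha^2$ is bounded above and below, independently of $\beta$, and $\mu_2^2\leq\mu_1\mu_2$. Hence
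$$\Delta u\geq\mu_1^2\left(\tfrac12\rho[\xi_1]-R^\sigma[\xi_1]\right)-C\geq\tfrac\delta4u^2-C .$$
Evaluating at a maximum of $u$ bounds $u$. As $\mu_1\mu_2$ is bounded below, $\beta$ is uniformly equivalent to $\sigma$.
\end{proof}

\subsection{The round sphere}

\begin{proposition}\label{prop-round}
The round form is positively curved, and it has exactly one solution.
\end{proposition}
\begin{proof}
Work at the point $(0,0,1)$, and put $\omega_1=dx_1dy_1+dx_2dy_2$ and $\omega_2+i\omega_3=dz_1dz_2$. The normalised contact form is $\theta=\frac1{\sqrt2}\sum(x_jdy_j-y_jdx_j)$, and
$$\omega=\sqrt2\,\omega_1,\qquad\alpha=-\sqrt2\,\omega_3,\qquad\rho=-6\,\omega_2 .$$
The $(1,0)$-forms of $K$ are spanned by $dx_1-idx_2$ and $dy_1+idy_2$, so $-\omega_2$ is positive. The solution given by the unit ball is $\beta_0=-\sqrt2\,\omega_2$, and $\rho=\lambda\beta_0$ with $\lambda>0$.

All these tensors are invariant under $SU(3)$, which acts transitively with stabiliser $SU(2)$. By \eqref{trace}, in a unitary coframe,
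$$R^{\beta_0}_{A\bar BC\bar D}=\kappa\left(\delta_{AD}\delta_{CB}-\tfrac12\delta_{AB}\delta_{CD}\right)$$
for a constant $\kappa$, and \eqref{bianchi} gives $\kappa=\lambda/3$. For a unit vector $\xi$ we get $R^{\beta_0}[\xi]=\lambda/6<\lambda/2$, which is \eqref{positive}.

Now let $\beta$ be any solution, and apply Lemma \ref{lem-schwarz} with $\sigma=\beta_0$. We obtain
$$\Delta u\geq\tfrac\lambda2(\mu_1-\mu_2)^2-\tfrac\lambda6(\mu_1-\mu_2)^2 .$$
Since $\mu_1\mu_2=1$, at a maximum of $u=\mu_1+\mu_2$ we have $\mu_1=\mu_2=1$. So $u\leq2$ everywhere, which forces $\beta=\beta_0$.
\end{proof}

\section{Higher derivatives}\label{sec-higher}

This section needs no curvature hypothesis. Together with Proposition \ref{prop-C0}, the following result proves the first statement of Theorem \ref{thm2}.

\begin{proposition}\label{prop-higher}
Let $\psi_k\to\psi$ be strongly pseudoconvex forms, and let $\beta_k$ be solutions for $\psi_k$ which are bounded in $C^0$. Then the $\beta_k$ are bounded in $C^\infty$.
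\end{proposition}

We assume that $H$ is fixed and work in a Darboux chart, which identifies an open set of $M$ with an open set in the Heisenberg group. Let $\theta_0$ be the standard contact form and $X_1,\dots,X_4$ the left invariant frame of $H$, dual to $dx_1,\dots,dx_4$. Balls and distances refer to the Carnot--Carath\'eodory metric, and $\delta_r$ denotes the dilation by $r$.

\subsection{Equicontinuity}

We use the weak Harnack inequality for H\"ormander vector fields, obtained by Moser iteration \cite{CDG,Lu}. Let $(a_{ij})$ be a symmetric matrix of functions with eigenvalues in $[\Lambda^{-1},\Lambda]$. There are $q,C>0$, depending only on $\Lambda$, such that if $f\geq0$ and $\sum X_i(a_{ij}X_jf)\leq0$ on a ball $B_{4r}$ then
\begin{equation}\label{harnack}
\Big(\frac1{|B_r|}\int_{B_r}f^q\Big)^{1/q}\leq C\inf_{B_r}f .
\end{equation}
By \eqref{divform} and the $C^0$ bound, \eqref{harnack} applies when $f\geq0$ and $\Delta f\leq0$, uniformly in $k$.

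\begin{lemma}\label{lem-holder}
The $\beta_k$ are equicontinuous.
\end{lemma}
\begin{proof}
We follow the argument of Evans and Krylov, as in \cite[Section 17.4]{GT}. Near a given point choose a convergent sequence of unimodular coframes, and drop $k$ from the notation. The matrix $h$ of $\beta$ takes values in a fixed compact set of positive Hermitian matrices of determinant $1$. So there are $c>0$ and constant positive matrices $\sigma_1,\dots,\sigma_N$, spanning the Hermitian matrices, such that at each point $y$
$$h(y)=\sum t_j(y)\,\sigma_j\qquad\text{with }c\leq t_j(y)\leq c^{-1}.$$
The functions $w_j=\tr(h^{-1}\sigma_j)$ determine $h$. For any two points $x,y$,
\begin{equation}\label{concave}
\sum t_j(y)\big(w_j(x)-w_j(y)\big)=\tr\big(h(x)^{-1}h(y)\big)-2\geq0 .
\end{equation}

Lemma \ref{lem-schwarz} gives $\Delta w_j\geq-C$. In a small neighbourhood, a large multiple $\varphi$ of the squared Euclidean distance from the given point has $\Delta\varphi\geq C$. So $\Delta(w_j+\varphi)\geq0$. Fix a centre in this neighbourhood, and let $M_j(r)$ and $m_j(r)$ be the supremum and infimum of $w_j$ on $B_r$. Applying \eqref{harnack} to $\sup_{B_{4r}}(w_j+\varphi)-(w_j+\varphi)$ gives
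\begin{equation}\label{har2}
\Big(\frac1{|B_r|}\int_{B_r}\big(M_j(4r)-w_j\big)^q\Big)^{1/q}\leq C\big(M_j(4r)-M_j(r)+r\big).
\end{equation}
In \eqref{concave} take $y\in B_r$, and let $x\in B_{4r}$ approach the infimum of $w_l$. This bounds $w_l(y)-m_l(4r)$ by $c^{-2}\sum_j(M_j(4r)-w_j(y))$, and therefore
$$M_l(4r)-m_l(4r)\leq(1+c^{-2})\sum_j\big(M_j(4r)-w_j(y)\big).$$
Put $o(r)=\sum_j(M_j(r)-m_j(r))$. Taking $L^q$ averages in $y$ and using \eqref{har2}, we get $o(4r)\leq C(o(4r)-o(r)+r)$. Thus $o(r)\leq(1-C^{-1})\,o(4r)+r$, and iteration gives a uniform H\"older estimate.
\end{proof}

\subsection{Rescaling}

Let $V$ be the $5$-dimensional space of constant $2$-forms in $dx_1,\dots,dx_4$ which have zero wedge product with $d\theta_0$. We can write $\psi_k=\theta_0\wedge a_k$ and $\theta_k\wedge\beta_k=\theta_0\wedge b_k$, where $a_k$ and $b_k$ are functions with values in $V$. The equations become
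\begin{equation}\label{flat}
a\wedge b=0,\qquad b^2=a^2,\qquad d_Hb=\sum dx_i\wedge X_ib=0 .
\end{equation}
They are preserved when $a$ and $b$ are composed with a left translation or a dilation.

Let $\|f\|_{m,B}$ be the sum of the $L^2(B)$ norms of the derivatives $X_If=X_{i_1}\cdots X_{i_l}f$ of order $l\leq m$. We use two facts from \cite{Folland}. First, this norm controls the ordinary Sobolev norm of order $m/2$ on compact subsets of $B$. Second, for any left invariant frame $Y_1,\dots,Y_4$ of $H$,
\begin{equation}\label{folland}
\|f\|_{m,B_1}\leq C\Big(\big\|\textstyle\sum Y_i^2f\big\|_{m-2,B_2}+\|f\|_{0,B_2}\Big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-higher}]
Fix an even integer $m\geq12$ and a ball $U$ whose closure lies in the chart. Let $\ell(x)$ be the distance from $x\in U$ to $\partial U$. For $0<r\leq\frac18$ and $y\in B_4$ put
$$b_k^{x,r}(y)=b_k\big(x\cdot\delta_{r\ell(x)}y\big),\qquad N_k(r)=\sup_{x\in U}\big\|b_k^{x,r}-b_k(x)\big\|_{m,B_1}.$$
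It is enough to find $r_0>0$ with $N_k(r_0)\leq1$ for all $k$, since $m$ and $U$ are arbitrary. Suppose that there is no such $r_0$. Each $N_k$ is continuous and tends to $0$ with $r$. So along a subsequence there are $r_k\to0$ with $N_k(r_k)=1$. Choose points $x_k$ at which the norm is at least $\frac12$, and from now on write $a_k,b_k$ for the functions rescaled by $(x_k,r_k)$.

The ball $B_3$ is covered by a bounded number of the balls which occur in $N_k(r_k)$, all of comparable radius. Hence $\|b_k\|_{m,B_3}$ is bounded. After passing to a subsequence, $a_k$ converges smoothly to a constant $a_\infty$. By Lemma \ref{lem-holder} we may also assume that $b_k$ converges uniformly to a constant $b_\infty$.

The forms $d\theta_0,a_\infty,b_\infty$ define a left invariant metric. They also give a splitting $V=V^+\oplus V^-$, in which $V^+$ is spanned by $a_\infty,b_\infty$ and $V^-$ consists of the anti-self-dual forms. Write
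$$b_k-b_\infty=g_k+f_k,\qquad g_k\in V^+,\quad f_k\in V^- .$$
By the implicit function theorem, the two algebraic equations in \eqref{flat} take the form $g_k=G(a_k,f_k)$. Here $G$ is smooth, and both $G$ and $\partial G/\partial f$ vanish at $(a_\infty,0)$.

We claim that $\|g_k\|_{m,B_2}\to0$. For $|I|\leq m/2$ the functions $X_If_k$ are bounded in the ordinary Sobolev norm of order $3$, locally in $B_3$. Since $f_k\to0$ uniformly, they tend to $0$ uniformly on $B_2$. Now expand $X_Ig_k$, for $|I|\leq m$, by the chain rule. The term $(\partial G/\partial f)X_If_k$ tends to $0$ in $L^2$, because its coefficient tends to $0$ uniformly. Every other term has a factor which tends to $0$ uniformly, namely a derivative of $a_k$ or a derivative of $f_k$ of order at most $m/2$. Of its remaining factors, at most one fails to be uniformly bounded, and that one is bounded in $L^2$. This proves the claim.

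The differential equation in \eqref{flat} is $d_Hf_k=-d_Hg_k$. Since $d_H^*f_k=*d_Hf_k$, formula \eqref{weitz} gives
$$\sum Y_i^2f_k=(d_H{*}+d_H^*)\,d_Hg_k .$$
By \eqref{folland} we get $\|f_k\|_{m,B_1}\to0$. So $\|b_k-b_k(0)\|_{m,B_1}\to0$, contrary to the choice of $x_k$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec-proof}

In this section $M=S^5$, and the contact structures are diffeomorphic to the standard one. By Gray's theorem this holds for all forms in $\cP_0$. We call a solution $\beta$ \emph{regular} if $X_\beta$ is smooth.

\subsection{Excluding singular points}

\begin{proposition}\label{prop-smooth}
If $\int_{X_\beta}|\Phi|^2<\infty$, then $X_\beta$ is smooth and diffeomorphic to $B^6$.
\end{proposition}
\begin{proof}
Put $X=X_\beta$. The form $\Phi$ generates the canonical sheaf. Being square integrable, it extends holomorphically to any resolution. So $X$ has canonical singularities of index one.

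We use two theorems of Reid \cite{Reid} (see also \cite[Sections 5.3 and 6.3]{KM}). A threefold with canonical singularities has a crepant partial resolution with terminal singularities, obtained by finitely many blow-ups. Terminal threefold singularities of index one are isolated hypersurface singularities. Our singularities are isolated, hence algebraic, and the centres of the blow-ups lie over them. So we get a projective crepant map $\pi:X'\to X$, with $X'$ terminal, which is an isomorphism over the smooth part of $X$. If $\pi$ contracts no divisor then $X$ is already terminal, and we take $X'=X$.

Let $r$ be a strictly plurisubharmonic defining function on $X$. Adding a small multiple of the curvature of a relatively ample line bundle to $dd^c\pi^*r$, we obtain a K\"ahler form $\varpi$ on $X'$ which equals $dd^cr$ near $M$.

Near each of its singular points, $X'$ is a hypersurface $\{p=0\}$ in a small ball $B\subset\bC^4$, and $\varpi$ is the restriction of a K\"ahler form on $B$. Replace this hypersurface by $\{p=\epsilon\zeta\}$, where $\zeta$ is a cut-off function equal to $1$ on the ball of half the radius and to $0$ near $\partial B$. For small $\epsilon\neq0$ this is a smooth symplectic submanifold, diffeomorphic to the Milnor fibre. Doing this at every singular point gives a strong symplectic filling $W$ of the standard contact sphere. In $B$, the form $\pi^*\Phi$ is the residue of a unit times $dz_1\cdots dz_4/p$. The corresponding residue trivialises the canonical bundle of the Milnor fibre, so $c_1(W)=0$. By Proposition \ref{prop-ball}, $W$ is diffeomorphic to $B^6$.

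Suppose that $\pi$ contracts a divisor. This divisor is projective, so it contains a compact curve which misses the finitely many singular points of $X'$. We can take the balls $B$ disjoint from the curve. It is then a $2$-cycle in $W$ of positive symplectic area, which is impossible. So $X'=X$.

Let $F\subset W$ be the union of the Milnor fibres. The pieces of $X$ which they replace are cones, so by excision $H_4(W,F)\cong H_4(X)$, with real coefficients. This group vanishes because $X$ is a Stein space of dimension $3$ \cite{Narasimhan}. Hence $H_3(F)$ injects into $H_3(W)=0$. But the Milnor fibre of a singular point has $H_3\neq0$ \cite{Milnor}. So $X$ has no singular points, and $X=W$.
\end{proof}

This applies to the solution $\beta$ defined by any filling $Z$, since $Z$ has finite volume. The Remmert reduction $Z\to X_\beta$ is then a proper map of degree one between smooth manifolds, and it matches two nowhere vanishing holomorphic volume forms. So it is an isomorphism. We conclude that \emph{every filling is a Stein ball, and the isomorphism classes of fillings of $\psi$ correspond bijectively to the regular solutions}.

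\subsection{Limits of regular solutions}

\begin{proposition}\label{prop-limit}
If $\psi_k\to\psi$, and regular solutions $\beta_k$ converge to a solution $\beta$, then $\beta$ is regular.
\end{proposition}
\begin{proof}
Put $X_k=X_{\beta_k}$ and $X=X_\beta$. Choose a convergent sequence of $2$-forms $\nu_k$ on $S^5$ with $d\nu_k=\psi_k$. Since $X_k$ is a ball, Stokes' theorem shows that $\int_{X_k}|\Phi_k|^2$ is a constant multiple of $\int_M\nu_k\wedge\theta_k\wedge\beta_k$. So these volumes are bounded. By Proposition \ref{prop-smooth} it is enough to show that the bound passes to $X$.

We first find CR functions on the limit which are limits of CR functions. Let $\db_k$ be the tangential Cauchy--Riemann operator of the $k$th CR structure, and $\Box_k$ its Laplacian on $(0,1)$-forms. In dimension five, $\Box_k$ satisfies Kohn's subelliptic estimates \cite{FK}
$$\|\eta\|_{s+1}\leq C_s\big(\|\Box_k\eta\|_s+\|\eta\|_0\big)$$
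in ordinary Sobolev norms. The constants are independent of $k$, because the structures converge. Hence the spectral projection $\Pi_k$ for the interval $[0,1]$ has rank at most some fixed $N$. Also, the inverse $G_k$ of $\Box_k$ on the complementary subspace is bounded in each Sobolev norm, uniformly in $k$. If $g$ is a CR function for the limiting structure, then $\db_kg\to0$. So
$$g_k=g-\db_k^*G_k\db_kg\qquad\text{satisfies}\qquad g_k\to g,\quad\db_kg_k=\Pi_k\db_kg .$$
Choose CR functions $z_1,z_2,z_3$ on the limit with $dz_1\wedge dz_2\wedge dz_3\not\equiv0$. For each $i$ and $k$, the span of $z_i,z_i^2,\dots,z_i^{N+1}$ contains a unit vector annihilated by $\Pi_k\db_k$. Passing to a subsequence, we find non-constant polynomials $q_i$ such that $f=(q_1(z_1),q_2(z_2),q_3(z_3))$ is a limit of maps $f_k:M\to\bC^3$ which are CR for the $k$th structure. The functions $j=j_f$ and $j_k=j_{f_k}$ of \eqref{jac} satisfy $j_k\to j$ on $M$, and $j\not\equiv0$.

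Extend all these functions holomorphically. Almost every $y\in\bC^3$ is a regular value of $f$ and of every $f_k$, and lies outside the images of $M$ and of the singular points of $X$. For such $y$, the Bochner--Martinelli form $\mathsf B_y$ gives
$$\sum_{x\in X,\ f(x)=y}j(x)^l=\int_Mj^l\,f^*\mathsf B_y\qquad(l=0,1,2,\dots),$$
and likewise on $X_k$. The right hand sides converge. So for large $k$ the fibres over $y$ have the same number of points, and the values of $j_k$ on $f_k^{-1}(y)$ converge, as an unordered tuple, to those of $j$ on $f^{-1}(y)$. By change of variables and Fatou's lemma,
$$\int_X|\Phi|^2=\int_{\bC^3}\sum_{f(x)=y}|j(x)|^{-2}\,dy\leq\liminf\int_{X_k}|\Phi_k|^2<\infty .\qedhere$$
\end{proof}

\subsection{Counting the fillings}

Let $n(\psi)$ be the number of regular solutions for $\psi$. Take a sequence $\psi_k\to\psi$ in $\cP_0$. We have proved three facts.
\begin{enumerate}
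\item Any sequence of regular solutions for $\psi_k$ has a subsequence converging to a regular solution for $\psi$. This follows from Propositions \ref{prop-C0}, \ref{prop-higher} and \ref{prop-limit}.
\item Two sequences of solutions for $\psi_k$ with the same regular limit agree for large $k$. This follows from Lemmas \ref{lem-locuniq} and \ref{lem-H0}.
\item Every regular solution for $\psi$ is a limit of regular solutions for $\psi_k$. This follows from Proposition \ref{prop-DL} and Lemma \ref{lem-H0}.
\end{enumerate}
Applied to a constant sequence, the first two facts show that $n(\psi)$ is finite. In general they give $n(\psi_k)\leq n(\psi)$ for large $k$, and the third fact gives the opposite inequality. So $n$ is locally constant on $\cP_0$. By Proposition \ref{prop-round} we have $n(\psi_0)=1$. Hence $n=1$ on $\cP_0$, and Theorem \ref{thm1} is proved.

\begin{remark*}
The curvature condition was used only to bound $\beta$ in $C^0$, and to count the solutions for $\psi_0$. So along any path of strongly pseudoconvex forms starting at $\psi_0$, the filling can be continued for as long as $\hat\Psi|_M$ stays bounded.
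\end{remark*}

\section{Examples}\label{sec-examples}

\subsection{Holomorphic volume forms on the ball}

We first explain what \eqref{positive} means when $\sigma$ is a solution.

\begin{lemma}\label{lem-spherical}
Suppose that $\psi$ has a solution $\beta$ whose CR structure is locally that of the sphere, and that $\theta$ has positive Webster scalar curvature. Then $\psi$ is positively curved.
\end{lemma}
\begin{proof}
The connection of $\beta$ is metric and torsion-free along $H$, so along $H$ it is the Tanaka--Webster connection. Regard its curvature as a $2$-form with values in $\Lambda^-_H$. By Webster's decomposition \cite{Webster}, the component in $\Lambda^-_H\otimes\Lambda^-_H$ is the Chern--Moser tensor, which vanishes here, plus a multiple of the identity given by the scalar curvature. The real $(1,1)$-forms of $K$ are $\bR\beta\oplus\Lambda^-_H$. So by Lemma \ref{lem-ricci}
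$$R^\beta_{A\bar BC\bar D}=\kappa\left(\delta_{AD}\delta_{CB}-\tfrac12\delta_{AB}\delta_{CD}\right)+\tfrac12\left(\rho_{A\bar B}-\tfrac12\tr\rho\;\delta_{AB}\right)\delta_{CD},$$
where $\kappa$ is a universal multiple of the scalar curvature. The round sphere shows that this multiple is positive. From \eqref{bianchi} we get $\tr\rho=6\kappa$, and then $\frac12\rho_{1\bar1}-R^\beta_{1\bar11\bar1}=\kappa>0$.
\end{proof}

Now take the unit ball with the form $e^g\,dz_1dz_2dz_3$, where $g$ is holomorphic up to the boundary. The normalised contact form is $e^w$ times the round one, where $w=\frac12\Re g$. Its Webster scalar curvature $s$ satisfies
$$e^ws=s_0+Lw-c\,|d_Hw|^2,$$
where $s_0,c>0$ are constants and $L$ is a multiple of the sub-Laplacian \cite{Lee}. The right hand side is concave in $w$, so the functions $g$ with $s>0$ form a convex set. This set contains $0$. For $|a|<1$ it also contains $-4\log(1-\langle z,a\rangle)$, which up to a constant is the logarithm of the Jacobian of an automorphism. By Lemma \ref{lem-spherical}, $\cP_0$ therefore contains all the forms
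$$\Re\Big(\prod_j(1-\langle z,a_j\rangle)^{-4t_j}\,dz_1dz_2dz_3\Big)\Big|_{S^5},\qquad|a_j|<1,\quad t_j\geq0,\quad\sum t_j\leq1 .$$
Take a single factor, with $0<t<\frac12$, and let $|a|\to1$. The volume $\int\theta\wedge\omega^2$ has a finite positive limit, while concavity gives $s\geq c'(1-|a|)^{2t-1}$ at the point $a/|a|$, with $c'>0$. So the solutions over $\cP_0$ have unbounded curvature, even after normalising the volume.

\subsection{A borderline example: $S^2\times S^3$}

Let $M=SO(4)/SO(2)$ be the unit tangent bundle of $S^3$. Write $\varphi_{ij}$, $0\leq i,j\leq3$, for the Maurer--Cartan forms of $SO(4)$, with $d\varphi_{ij}=\sum\varphi_{ik}\wedge\varphi_{kj}$, and put
$$\theta=\varphi_{01},\qquad\eta=\varphi_{02}-i\varphi_{03},\qquad\zeta=\varphi_{12}+i\varphi_{13}.$$
Then $d\theta=-\Re(\eta\wedge\zeta)$ and
$$d\eta=\theta\wedge\bar\zeta+i\varphi_{23}\wedge\eta,\qquad d\zeta=-\theta\wedge\bar\eta-i\varphi_{23}\wedge\zeta .$$
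With $\alpha=\Im(\eta\wedge\zeta)$, the form $\psi=\theta\wedge\alpha$ is closed and strongly pseudoconvex, and $\alpha+i\omega=-i\,\eta\wedge\zeta$. For every $t\in\bR$ the form
$$\beta_t=\tfrac i2\left(e^t\,\eta\wedge\bar\eta+e^{-t}\,\zeta\wedge\bar\zeta\right)$$
is a solution for $\psi$. So the set of solutions is not compact.

The structure equations give $\rho=2\beta_0$. They also show that the connection of $\beta_0$ is diagonal in the unitary coframe $e^1=-i\eta/\sqrt2$, $e^2=\zeta/\sqrt2$. Equations \eqref{trace} and \eqref{bianchi} then determine its curvature:
$$R^{\beta_0}[\xi]=\left(|\xi^1|^2-|\xi^2|^2\right)^2\leq\left(|\xi^1|^2+|\xi^2|^2\right)^2=\tfrac12\,\rho[\xi]\,\beta_0[\xi].$$
Thus $\psi$ satisfies \eqref{positive} with $\geq$ in place of $>$. This proves the last statement of Theorem \ref{thm2}.

\appendix

\section{Symplectic background}\label{appendix}

The theorem of Eliashberg, Floer and McDuff \cite[Theorem 1.5]{McDuff} says that a strong symplectic filling of the standard contact sphere is diffeomorphic to a ball, provided that the symplectic form vanishes on spherical classes. We need a variant, which follows from it by standard Gromov--Witten theory.

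\begin{proposition}\label{prop-ball}
Let $(W,\varpi)$ be a connected strong symplectic filling of the standard contact $S^5$ with $c_1(W)=0$. Then $W$ is diffeomorphic to $B^6$.
\end{proposition}
\begin{proof}
It is enough to show that $H^2(W;\bR)=0$. After adding a collar, we can glue to $W$ the complement of a ball in $\bC\mathbb P^3$, with a multiple of the Fubini--Study form. The result is a closed symplectic $6$-manifold $\hat W$, containing a hyperplane $D$ with its standard neighbourhood. Let $h$ be the class dual to $D$. Then $c_1(\hat W)=4h$, and $h^3$ is dual to a point.

Every symplectic $6$-manifold is semipositive. So the quantum product $*$ is defined over the Novikov field, it is associative and graded commutative, and the divisor axiom holds \cite[Chapters 7 and 11]{MS}. The contribution of a class $A\in H_2(\hat W)$ to $x*y$ has degree $\deg x+\deg y-8h(A)$, and this must lie between $0$ and $6$.

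Let $a\in H^2(W)=H^2(W,\partial W)$, regarded as a class on $\hat W$. Then $h\cup a=0$. Only classes with $h(A)=0$ can contribute to $h*a$, and for $A\neq0$ the contribution vanishes by the divisor axiom. So $h*a=0$.

Only classes with $h(A)=1$ contribute to $h*h^3$, and the contribution is the count of rational curves through two points. Take an almost complex structure which is standard near $D$, and take both points in $D$. Consider a stable curve through them with $h(A)=1$. By positivity of intersections, it has a non-constant component inside $D$. This component must be a line, and any other non-constant component is disjoint from $D$. By connectedness there are no others. So the only curve is the line through the two points, which is regular. Hence $h*h^3$ is a non-zero element $q$ of the Novikov field, times the unit. Now
$$q\,a=(h*h^3)*a=h^3*(h*a)=0,$$
and so $a=0$.
\end{proof}

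\end{document}
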